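\documentclass[11pt]{amsart}
\usepackage{amssymb, hyperref}

\newcommand{\la}{\lambda}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\CC}{\mathcal C}
\newcommand{\core}[2]{\mathrm{core}_{#2}{#1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\law}{law}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Representations determined by their dimension]{Representations of symmetric groups\\determined by their dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Symmetric group, irreducible representations, character degrees, hook lengths, cores, random partitions, entropy}
\subjclass[2020]{05E10, 20C30, 05A17, 60C05}

\begin{document}
\begin{abstract}
  We show that the irreducible representations of $S_n$ have $(\frac12+o(1))p(n)$ different dimensions, where $p(n)$ is the number of partitions of $n$.
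  Thus almost every partition is determined up to conjugation by its number of standard tableaux, and almost every irreducible representation of $A_n$ is the only one of its dimension.
  The proof reconstructs a random partition from the sizes of its $p$-cores, for $p$ prime.
  We also show that almost every irreducible character of $S_n$ is determined by its value at a transposition.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:introduction}
Let $\la$ be a partition of $n$, and let $V_\la$ be the corresponding irreducible complex representation of $S_n$, with character $\chi_\la$ and dimension $f_\la$.
Twisting by the sign character replaces $\la$ by its conjugate $\la'$ and preserves the dimension.
We call $\la$ \emph{recognizable} if $\la$ and $\la'$ are the only partitions $\mu$ of $n$ with $f_\mu=f_\la$.

Much is known about how the shape of $\la$ governs the arithmetic of $V_\la$.
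Macdonald \cite{macdonald} expressed the $p$-adic valuation $v_p(f_\la)$ in terms of the $p$-core tower of $\la$.
Ayyer, Prasad and Spallone \cite{aps} read off the determinant of $V_\la$ from the $2$-core tower.
Here we ask the converse question: how much of $\la$ can be recovered from the valuations $v_p(f_\la)$, that is, from the single number $f_\la$?

Let $d(n)$ be the number of distinct values taken by $f_\la$ on partitions of $n$.
This is sequence \texttt{A060437} in \cite{oeis}, and it begins
\begin{displaymath}
  1, 1, 2, 3, 4, 5, 7, 12, 15, 22, 28, 38, 45, 52, 81, 107, 130, 179, 194, 280,\dotsc.
\end{displaymath}
It is bounded above by the number of pairs $\{\la,\la'\}$:
\begin{displaymath}
  1, 1, 2, 3, 4, 6, 8, 12, 16, 22, 29, 40, 52, 69, 90, 118, 151, 195, 248, 317,\dotsc.
\end{displaymath}
Coincidences among the dimensions are plentiful.
Herman and Chung \cite{herman-chung} found infinite families of non-conjugate partitions with the same hook lengths.
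Craven \cite{craven08} showed that the largest multiplicity of a character degree of $S_n$ tends to infinity, which settled a conjecture arising in Moret\'o's work \cite{moreto} on Brauer's Problem~1.
In \cite{craven24} he also took up the average multiplicity $p(n)/d(n)$, where $p(n)$ is the partition function.
This ratio is about $2.41$ at $n=49$, and we know of no earlier proof that it is bounded.
Our main result is that it tends to $2$:
\begin{theorem}
  \label{theorem:main}
  All but $O(p(n)/\log\log n)$ partitions of $n$ are recognizable, and
  \begin{displaymath}
    d(n)=\Big(\frac12+O\Big(\frac1{\log\log n}\Big)\Big)p(n).
  \end{displaymath}
\end{theorem}
In fact, the prime factorization of a typical dimension is far from those of all the others:
\begin{theorem}
  \label{theorem:refined}
  Fix $A\geq 1$.
  All but $O_A(p(n)/\log\log n)$ partitions $\la$ of $n$ have the following property:
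  if $\mu$ is a partition of $n$ other than $\la$ and $\la'$, then $v_p(f_\mu)\neq v_p(f_\la)$ for more than $(\log n)^A$ primes $p$.
\end{theorem}
For alternating groups the ambiguity of conjugation disappears:
\begin{corollary}
  \label{corollary:alternating}
  The proportion of irreducible characters of $A_n$ which share their degree with another irreducible character is $O(1/\log\log n)$.
\end{corollary}
Theorem~\ref{theorem:refined} also applies to other columns of the character table.
Chow and Paulhus \cite{chow-paulhus} showed how to identify any irreducible character of $S_n$ from polynomially many of its values.
For almost every character, one value is enough.
Let $g_\la$ be the multiplicity of the eigenvalue $-1$ of a transposition on $V_\la$; this is the integer whose parity is determined in \cite{aps}.
\begin{theorem}
  \label{theorem:values}
  Fix $A\geq 1$, and let $\gamma\in S_n$ move at most $(\log n)^A$ points.
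  For all but $O_A(p(n)/\log\log n)$ partitions $\la$ of $n$, the following hold for every partition $\mu$ of $n$:
  \begin{enumerate}
  \item If $|\chi_\mu(\gamma)|=|\chi_\la(\gamma)|$, then $\mu\in\{\la,\la'\}$.
  \item If $\gamma$ is odd and $\chi_\mu(\gamma)=\chi_\la(\gamma)$, then $\mu=\la$.
  \item If $g_\mu=g_\la$, then $\mu=\la$.
  \end{enumerate}
\end{theorem}

These results follow from a reconstruction theorem for partitions (Theorem~\ref{theorem:cores}).
We encode $\la$ as a doubly infinite binary sequence.
Roughly speaking, $f_\la$ records the correlations of this sequence at prime distances.
In Section~\ref{sec:tails} we recover the two sparse tails of the sequence from the large primes, up to a translation and a reflection.
Once the tails are known, further primes give linear equations for the centre.
There are fewer equations than unknowns, so we must use the fact that the unknowns are binary.
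In Section~\ref{sec:centre} an entropy argument reduces the solutions to a short list, and in Section~\ref{sec:proof} we eliminate the wrong entries of that list.
Theorem~\ref{theorem:values} is proved in Section~\ref{sec:values}.

\section{The Maya Diagram of a Partition}
\label{sec:diagram}
We recall the description of hooks in terms of beads; see \cite{olsson} for proofs.

A \emph{site} is an element of $\Z+\frac12$.
The two classes of sites modulo $2\Z$ are called \emph{runners}.
A \emph{diagram} is a function $\xi$ from the sites to $\{0,1\}$ such that
\begin{displaymath}
  \sigma(x)=\xi(x)-\mathbf 1_{x<0}
\end{displaymath}
has finite support.
We specify a diagram by either $\xi$ or $\sigma$.
A site with $\sigma(x)\neq0$ is a \emph{defect}.
It is a \emph{particle} if $x>0$, so that $\sigma(x)=1$, and a \emph{hole} if $x<0$, so that $\sigma(x)=-1$.
The \emph{charge} of a diagram is $\sum\sigma(x)$ and its \emph{energy} is $\sum x\sigma(x)$.
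We use the same words for the restriction of $\sigma$ to a set of sites.

Let $\xi_\la$ be the indicator function of $\{\la_i-i+\frac12\mid i\geq1\}$.
Then $\la\mapsto\xi_\la$ is a bijection from partitions of $n$ to diagrams of charge $0$ and energy $n$, and $\sigma_{\la'}(x)=-\sigma_\la(-x)$.
A \emph{hook} of a diagram is a pair of sites $y<x$ with $\xi(y)=0$ and $\xi(x)=1$; its length is $x-y$.
The hooks of $\xi_\la$ correspond to those of $\la$, with the same lengths.

Let $w_p(\xi)$ be the number of hooks whose length is divisible by $p$.
It is unchanged when $\xi$ is translated.
For a partition, $w_p(\la)=w_p(\xi_\la)$ is the $p$-weight, so $|\core\la p|=n-p\,w_p(\la)$.
By the hook-length formula,
\begin{equation}
  \label{eq:valuation}
  v_p(f_\la)=v_p(n!)-w_p(\la)\quad\text{for every prime }p>\sqrt n.
\end{equation}
For example, $(4,3,1)$ has particles at $\frac32,\frac72$ and holes at $-\frac12,-\frac52$.
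Its hook lengths are $6,4,4,3,2,1,1,1$.
So $w_3=2=v_3(8!)$, in agreement with $f_{(4,3,1)}=70$.

By (\ref{eq:valuation}), the dimension determines the size of the $p$-core for every prime $p>\sqrt n$.
We will show that these sizes usually determine the partition:
\begin{theorem}
  \label{theorem:cores}
  Fix $A\geq1$.
  There is a set $\mathcal G$ of non-self-conjugate partitions of $n$, containing all but $O_A(p(n)/\log\log n)$ partitions of $n$, with the following property.
  If $\la,\mu\in\mathcal G$ and $|\core\la p|=|\core\mu p|$ for all but at most $(\log n)^A$ primes $p>\sqrt n$, then $\mu\in\{\la,\la'\}$.
\end{theorem}
\begin{proof}[Deduction of Theorems~\ref{theorem:main} and~\ref{theorem:refined} and Corollary~\ref{corollary:alternating}]
  Take $\mathcal G$ from Theorem~\ref{theorem:cores}, with $A+1$ in place of $A$.
  Suppose that $\la\in\mathcal G$ fails the property in Theorem~\ref{theorem:refined} because of a partition $\mu$.
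  Then $\mu\notin\mathcal G$.
  If two members of $\mathcal G$ fail because of the same $\mu$, then their dimensions have different valuations at no more than $2(\log n)^A$ primes, so they are equal or conjugate.
  Hence at most $3(p(n)-|\mathcal G|)$ partitions fail, which proves Theorem~\ref{theorem:refined}.

  Theorem~\ref{theorem:main} follows, since there are at most $p(n)-|\mathcal G|$ self-conjugate partitions.

  The group $A_n$ has one irreducible character of degree $f_\la$ for each pair $\la\neq\la'$, and two of degree $f_\mu/2$ for each $\mu=\mu'$.
  For almost all $\la\neq\la'$, Theorem~\ref{theorem:refined} excludes both $f_\la=f_\mu$ and $f_\la=f_\mu/2$ when $\mu\notin\{\la,\la'\}$.
  This proves the corollary.
\end{proof}

The weight $w_p$ is a quadratic function of the diagram, but it responds linearly to changes near the origin.
For a finitely supported function $u$ on the sites, put
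\begin{displaymath}
  \Phi^\sigma_p(u)=\sum_x u(x)\sum_{j\in\Z\setminus\{0\}}\sigma(x+jp).
\end{displaymath}
\begin{lemma}
  \label{lemma:linear}
  Let $\xi$ and $\tilde\xi$ be diagrams such that $u=\xi-\tilde\xi$ is supported on $|x|<p/2$.
  Then
  \begin{displaymath}
    w_p(\tilde\xi)-w_p(\xi)=\Phi_p^\sigma(u)=\Phi_p^{\tilde\sigma}(u).
  \end{displaymath}
\end{lemma}
\begin{proof}
  The number of hooks of length $k\geq p$ is $\sum_x(1-\xi(x))\xi(x+k)$.
  No term involves two sites of $\supp u$.
  For $x\in\supp u$, the coefficient of $\xi(x)$ is
  \begin{displaymath}
    1-\xi(x-k)-\xi(x+k)=-\sigma(x-k)-\sigma(x+k),
  \end{displaymath}
  and $\sigma=\tilde\sigma$ at $x\pm k$.
  Now sum over $k=p,2p,\dotsc$.
\end{proof}

\section{Random Partitions}
\label{sec:random}
Until the end of Section~\ref{sec:proof}, $A\geq1$ is fixed and $n$ is large.
Implied constants, and positive constants denoted by $c$, may depend on $A$.
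Put
\begin{gather*}
  T=\sqrt{6n}/\pi,\qquad L=\log T,\qquad R=TL,\\
  M=(\log n)^A,\qquad m=\log M,\qquad Y=Tm.
\end{gather*}
Thus $L\leq M$ and $m\asymp\log L$.
The numerical exponents below have been chosen generously.
We use the prime number theorem with its classical error term in the following form: an interval of length $\ell\geq T/M^{601}$ inside $[T,4R]$ contains $(1+o(1))\ell/L$ primes.

\subsection{The Independent Model}
We use Fristedt's conditioning device \cite{fristedt}, adapted to diagrams.
Let $\PP$ be the law under which the sites are defects independently, with probabilities
\begin{displaymath}
  \rho(x)=\frac1{1+e^{|x|/T}}\asymp e^{-|x|/T}.
\end{displaymath}
At distance $R-jY$ from the origin we have $\rho\asymp M^j/T$, and the expected number of defects beyond this distance is $O(M^j)$.

The probability of a diagram is proportional to $q^{\text{energy}}$, where $q=e^{-1/T}$.
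So conditioning on the event $\Omega$ that the charge is $0$ and the energy is $n$ gives the uniform law $\PP_n$ on partitions of $n$.
By Jacobi's triple product identity,
\begin{equation}
  \label{eq:omega}
  \PP(\Omega)=\frac{p(n)q^n\prod_{j\geq1}(1-q^j)}{\sum_{j\in\Z}q^{j^2/2}}\asymp T^{-2},
\end{equation}
because the numerator is asymptotic to $(96n^3)^{-1/4}$ (see \cite{fristedt}) and the denominator has order $T^{1/2}$.
Call an event \emph{negligible} if its $\PP$-probability is smaller than every fixed power of $1/T$.
By (\ref{eq:omega}), the same then holds under $\PP_n$.
\begin{lemma}
  \label{lemma:transfer}
  Let $0\leq y\leq200Y$.
  Under $\PP$, the restriction of $\sigma$ to $[y,y+T]$ has any prescribed charge and energy with probability $O(e^{y/T}T^{-2})$.
  Consequently, if an event $E$ does not depend on the sites in $[y,y+T]$, then
  \begin{displaymath}
    \PP_n(E)\ll e^{y/T}\,\PP(E).
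  \end{displaymath}
\end{lemma}
\begin{proof}
  The interval has $N\asymp T$ sites, at which $\rho(1-\rho)\gg\kappa:=e^{-y/T}$.
  We have $|1-\rho+\rho e^{i\theta}|\leq\exp(-\rho(1-\rho)(1-\cos\theta))$.
  By Fourier inversion, the probability is at most
  \begin{displaymath}
    \int_{-1/2}^{1/2}\int_0^1\exp\Big(-c\kappa\sum_{j=0}^{N-1}\big(1-\cos2\pi(\alpha+j\beta)\big)\Big)\,d\alpha\,d\beta.
  \end{displaymath}
  With $\alpha'=\alpha+(N-1)\beta/2$, the inner sum equals
  \begin{displaymath}
    N-\frac{\sin\pi N\beta}{\sin\pi\beta}\cos2\pi\alpha'\gg N\min(1,N^2\beta^2)+N(1-|\cos2\pi\alpha'|).
  \end{displaymath}
  So the integral is
  \begin{displaymath}
    \ll(\kappa N)^{-1/2}\big((\kappa N^3)^{-1/2}+e^{-c\kappa N}\big)\ll\kappa^{-1}T^{-2}.
  \end{displaymath}
  Conditioning on the sites outside the interval gives $\PP(E\cap\Omega)\ll\kappa^{-1}T^{-2}\PP(E)$.
  Now apply (\ref{eq:omega}).
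\end{proof}

\subsection{Regular Partitions}
A \emph{window} is a set $J$ of $\lfloor T/M^{600}\rfloor$ consecutive sites in $[-200Y,-100Y]$.
For a site $z$ with $|z+R|\leq30Y$, let $J_z$ be the set of $x\in J$ such that $x-z$ is prime.
Let $\Theta(J,z)$ be the average of $w_{x-z}$ over the holes $x\in J_z$, minus its average over all $x\in J_z$.

Call $\la$ \emph{regular} if the diagrams of both $\la$ and $\la'$ satisfy the following conditions.
\begin{itemize}
\item[(R1)] There is no defect with $|x|>R+Y$, and there are at most $M^{501}$ defects with $|x|\geq R-500Y$.
  Also, $w_p\leq M^{502}$ for all $p\geq R-230Y$.
\item[(R2)] If two multisets of defects with $|x|\geq R-30Y$ have the same cardinality, at most four, and the same sum, then they are equal.
\item[(R3)] If $a>a'\geq R-10Y$ are particles on the same runner, then there are at least $M^5$ holes $b\leq-R+10Y$ with $a-b$ and $a'-b$ both prime.
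\item[(R4)] For every site $z\in[-2R,0]$, there are at least $M^5$ particles $a\geq R-10Y$ with $a-z$ prime.
\item[(R5)] If a site $z\in[-2R,-100Y]$ is not a hole, then there are at most $M^3$ particles $a\geq R-30Y$ for which $a-z$ is a hook length.
\item[(R6)] For every window $J$ and every site $z$ with $|z+R|\leq30Y$, the set $J_z$ contains at least $\sqrt T$ holes, and $|\Theta(J,z)-\sigma(z)|<1/4$.
\end{itemize}
A regular partition is not self-conjugate: otherwise two particles $a\neq a'$ supplied by (R4) would give $a+(-a)=a'+(-a')$, contrary to (R2).
\begin{lemma}
  \label{lemma:regular}
  All but $O(p(n)/M)$ partitions of $n$ are regular.
\end{lemma}
\begin{proof}
  We work under $\PP$.
  Each event that we discard will either be negligible, or have probability $O(1/M)$ and not depend on the sites in $[0,T]$.
  This suffices by Lemma~\ref{lemma:transfer}.

  \emph{Condition} (R1).
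  The first two assertions fail with probability $O(1/M)$, by Markov's inequality.
  Assume that they hold, and let $k\geq R-230Y$.
  At most $M^{501}$ hooks of length $k$ have both ends on the same side of the origin.
  The others join a hole to a particle.
  Their number is a sum of independent indicators, with mean at most $ke^{-k/T}\leq LM^{230}$.
  By Chernoff's bound it is at most $M^{501}$, outside a negligible event.
  No hook is longer than $2R+2Y$, so $w_p\leq4M^{501}$ for $p\geq R-230Y$.

  \emph{Condition} (R2).
  A failure gives a linear relation among at most eight distinct defects with $|x|\geq R-30Y$, with non-zero integer coefficients of absolute value at most four.
  One of these sites is determined by the others.
  So the expected number of such relations is $O(M^{240}/T)$.

  \emph{Condition} (R3).
  We use a theorem of Lavrik \cite{lavrik} (see also \cite{montgomery}): for every fixed $K$,
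  \begin{displaymath}
    \sum_{1\leq h\leq x}\Big(\sum_{h<k\leq x}\Lambda(k)\Lambda(k-h)-\mathfrak S(h)(x-h)\Big)^2\ll_K\frac{x^3}{(\log x)^K}.
  \end{displaymath}
  Here $\Lambda$ is the von Mangoldt function, and the singular series satisfies $\mathfrak S(h)\geq1$ for even $h$.
  Call an even $h\leq11Y$ exceptional if the term in parentheses exceeds $T/4$ in absolute value for some $x=iT$, with $i$ an integer in $[L,3L]$.
  Taking $K$ large shows that there are at most $T/M^{30}$ exceptional values.
  For every other even $h\leq11Y$, each interval between consecutive values of $x$ contains $\gg T/L^2$ primes $k$ with $k-h$ prime.

  The expected number of pairs of particles beyond $R-10Y$ with exceptional difference is $\ll M^{10}\cdot(T/M^{30})\cdot(M^{10}/T)$, so we may assume that there are none.
  Fix the particles, and let $a,a'\leq R+Y$ be as in (R3).
  Then $\gg T/L^2$ sites $b\in[-R+10Y-2T,-R+10Y]$ make both differences prime.
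  The expected number of holes among them is $\gg M^8$, and Chernoff's bound applies.

  \emph{Condition} (R4).
  There are $\gg T/L$ sites $a\in[R-10Y,R-10Y+T]$ with $a-z$ prime.
  The expected number of particles among them is $\gg M^9$, and Chernoff's bound applies again.

  \emph{Condition} (R5).
  Fix $z$.
  Consider the triples of sites $(a,a',b)$ with
  \begin{displaymath}
    a\geq R-30Y,\quad a'\geq69Y,\quad b\leq-69Y,\quad a'\neq a,\quad a'-b=a-z.
  \end{displaymath}
  Say that a set of sites is \emph{present} if all its members are defects.
  If (R1) holds and $z$ is not a hole, then each particle counted in (R5) is the first entry of a present triple, because $a-z\geq R+70Y$.

  The expected number of present triples is $\ll M^{30}\cdot LM^{-70}$.
  If we fix the site $a'$, or the site $b$, the expected number of present pairs which complete it to a triple is $\ll M^{30}M^{-69}$.
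  If a family of sets has at most one present member on average, then the probability that $j$ disjoint members are present is at most $1/j!$ (as in \cite{erdos-tetali}).
  So, outside a negligible event, none of these families, for any choice of the fixed sites in $[-2R,2R]$, has $M$ disjoint present members.

  By taking a maximal disjoint family, we obtain a set of at most $3M$ sites which meets every present triple.
  When $a'$ or $b$ is fixed, each completing pair meets at most two others.
  So a given site is the second or third entry of at most $3M$ present triples.
  The number of first entries is therefore at most $3M(1+3M)\leq M^3$.

  \emph{Condition} (R6).
  Fix $J$ and $z$, and condition on $\sigma$ outside $J$.
  We may assume that this restriction extends to a diagram satisfying (R1).
  Let $\eta=-\sigma|_J$ be the indicator of the holes in $J$.
  For $x\in J_z$, Lemma~\ref{lemma:linear} gives
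  \begin{equation}
    \label{eq:window}
    w_{x-z}=w^\circ_{x-z}+\sum_{y\in J}\eta(y)\big(\sigma(y-x+z)+\sigma(y+x-z)\big),
  \end{equation}
  where $w^\circ_{x-z}$ does not depend on $\eta$.
  The terms with $|j|\geq2$ have vanished by (R1).
  The sites $y\pm(x-z)$ lie at distance at least $R-500Y$ from the origin.
  Hence $0\leq w_{x-z}\leq B:=M^{503}$ for every $\eta$.

  Let $N=|J_z|$, and let $\rho$ be the value of $\rho(x)$ at some site of $J$.
  Then $\rho(x)=\rho(1+O(M^{-600}))$ on $J$, and $N\rho=T^{1-o(1)}$.
  Put
  \begin{displaymath}
    D=\sum_{x\in J_z}\eta(x),\qquad G=\sum_{x\in J_z}(\eta(x)-\rho)w_{x-z}.
  \end{displaymath}
  By (\ref{eq:window}) and independence,
  \begin{align*}
    \EE G&=\sum_{x\in J_z}\rho(x)(1-\rho(x))\big(\sigma(z)+\sigma(2x-z)\big)+O(N\rho BM^{-600})\\
    &=N\rho\,(\sigma(z)+o(1)),
  \end{align*}
  since $\sigma(2x-z)\neq0$ for at most $M^{501}$ values of $x$.
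  By (\ref{eq:window}) and (R1), changing one value of $\eta$ changes $G$ by at most $3B$.
  By the bounded differences inequality \cite{mcdiarmid}, both $G$ and $D$ are within $T^{2/3}$ of their means, outside a negligible event.
  Then $D=N\rho(1+O(M^{-600}))\geq\sqrt T$, and
  \begin{displaymath}
    \Theta(J,z)=\frac1D\sum_{x\in J_z}\Big(\eta(x)-\frac DN\Big)w_{x-z}=\frac GD+O(BM^{-600})=\sigma(z)+o(1).
  \end{displaymath}
  There are only polynomially many pairs $(J,z)$, so the lemma follows.
\end{proof}

\section{Recovering the Tails}
\label{sec:tails}
Given partitions $\la$ and $\mu$ of $n$, call a prime $p>\sqrt n$ \emph{concordant} if $w_p(\la)=w_p(\mu)$.
Call $\la$ and $\mu$ \emph{close} if all but at most $M$ primes $p>\sqrt n$ are concordant.
\begin{lemma}
  \label{lemma:tails}
  Let $\la$ and $\mu$ be regular and close.
  After replacing $\mu$ by $\mu'$ if necessary, there is an integer $s$ with $|s|\leq11Y$ such that
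  \begin{equation}
    \label{eq:agree}
    \xi_\la(x)=\xi_\mu(x+s)
  \end{equation}
  for all sites with $|x|\geq120Y$.
\end{lemma}
\begin{proof}
  By (R1), if $p>R+Y$, then $w_p$ counts the hooks of length exactly $p$, and each of these joins a hole to a particle.
  Label the runners $0$ and $1$.

  \emph{Step 1: finding $s$.}
  The argument resembles Whitney's recovery of a graph from its line graph \cite{whitney}.
  Form a bipartite graph $\Gamma$ whose vertices are the particles $a\geq R-10Y$ of $\la$ on runner $0$, and the holes $b\leq-R+10Y$ of $\la$ on runner $1$.
  Join $a$ to $b$ if $a-b$ is a concordant prime.
  By (R2), different pairs $(a,b)$ have different differences, so the requirement of concordance removes at most $M$ edges.
  By (R3) and (R4), for $\la$ and $\la'$, both sides are non-empty, and any two vertices on the same side, equal or not, have at least two common neighbours.
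  Hence $\Gamma$ is connected, every degree is at least two, and any two adjacent edges lie on a $4$-cycle.

  For each edge $e=(a,b)$, the partition $\mu$ has a hook $e^*=(a^*,b^*)$ with $a^*-b^*=a-b\geq2R-20Y$.
  Both its ends are at distance at least $R-21Y$ from the origin, so it is unique by (R2).
  The map $e\mapsto e^*$ is injective.

  Let $e_1,e_2,e_3,e_4$ be the edges of a $4$-cycle, in order.
  The lengths of $e_1$ and $e_3$ have the same sum as those of $e_2$ and $e_4$, so
  \begin{displaymath}
    a_1^*+a_3^*+b_2^*+b_4^*=a_2^*+a_4^*+b_1^*+b_3^*.
  \end{displaymath}
  By (R2), $a_1^*\in\{a_2^*,a_4^*\}$ and $b_1^*\in\{b_2^*,b_4^*\}$.
  By injectivity, $e_1^*$ shares one of its ends with $e_2^*$ and the other with $e_4^*$.

  It follows that the images of the edges at a vertex $v$ meet pairwise.
  They are edges of a bipartite graph, so they have a unique common end $\phi(v)$.
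  Looking at a $4$-cycle through $e=(a,b)$, we see that $\phi(a)$ and $\phi(b)$ are the two different ends of $e^*$.
  As $\Gamma$ is connected, $\phi$ either takes particles to particles and holes to holes, or interchanges the two kinds.
  In the second case replace $\mu$ by $\mu'$ and $\phi$ by $-\phi$.
  Now $\phi(a)-\phi(b)=a-b$ on every edge, so $\phi(v)=v+s$ for a fixed integer $s$.
  By (R1), $|s|\leq11Y$.

  \emph{Step 2: from one end to the opposite tail.}
  Suppose that (\ref{eq:agree}) holds at all particles $a\geq R-10Y$ of $\la$ on one runner.
  We claim that it holds at all sites $z\leq-120Y$ on the other runner.

  If $z<-R-20Y$, this follows from (R1).
  Otherwise (R4) gives more than $M^3$ particles $a\geq R-10Y$ of $\la$ for which $a-z$ is a concordant prime.
  These particles lie on the first runner, so each $a+s$ is a particle of $\mu$.
  If $z$ is a hole of $\la$, or $z+s$ is a hole of $\mu$, then all these primes are hook lengths of one of the two partitions.
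  They exceed $R+Y$, so they are hook lengths of both.
  By (R5), $z$ is then a hole of $\la$ and $z+s$ is a hole of $\mu$.
  This proves the claim.

  Applying the claim to $\la'$ and $\mu'$ gives its mirror image: if (\ref{eq:agree}) holds at all holes $b\leq-R+10Y$ of $\la$ on one runner, then it holds at all sites $z\geq120Y$ on the other.

  \emph{Step 3: the remaining two tails.}
  By Steps 1 and 2, (\ref{eq:agree}) holds for $x\leq-120Y$ on runner $1$, and for $x\geq120Y$ on runner $0$.
  Let $z\leq-R+10Y$ be a hole of $\la$ on runner $0$, and choose a window $J\subset[-160Y,-150Y]$.
  The set $J_z$ lies on runner $1$.
  So the holes of $\mu$ in $(J+s)_{z+s}=J_z+s$ are the translates of the holes of $\la$ in $J_z$.
  By closeness, (R1) and (R6),
  \begin{displaymath}
    |\Theta_\la(J,z)-\Theta_\mu(J+s,z+s)|\leq2M^{503}/\sqrt T=o(1).
  \end{displaymath}
  Now (R6) forces $\sigma_\mu(z+s)=\sigma_\la(z)$.
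  Thus (\ref{eq:agree}) holds at every such $z$.
  By Step 2, it holds for $x\geq120Y$ on runner $1$.
  By Step 2 once more, it holds for $x\leq-120Y$ on runner $0$.
\end{proof}

\section{Weighing the Centre}
\label{sec:centre}
Let $\CC$ be the set of sites with $|x|<200Y$, and put
\begin{displaymath}
  I_1=[0.6R,\,0.65R],\qquad I_2=[0.7R,\,0.75R].
\end{displaymath}
For an interval $I$, let $\mathcal P(I)$ be the set of primes $p$ with $p+\CC\subset I$.
For a function $U$ on $\CC$, extended by zero, put
\begin{displaymath}
  \Phi_I(U)=\big(\Phi^\sigma_p(U)\big)_{p\in\mathcal P(I)}.
\end{displaymath}
The linear maps $\Phi_{I_1}$ and $\Phi_{I_2}$ depend only on the restriction $\tau$ of $\sigma$ to $|x|\geq R/2$.
If $I$ is contained in $I_1$ or $I_2$, then $\Phi_I$ involves no site of $(I_1\cup I_2)\setminus I$, since the sites $x+jp$ with $j\neq1$ are negative or greater than $R$.

Write $X=\sigma|_\CC$.
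The \emph{fibre} $\mathcal N(\sigma)$ is the set of all restrictions $X^*$ of diagrams to $\CC$ which have the same charge, the same energy, and the same images under $\Phi_{I_1}$ and $\Phi_{I_2}$ as $X$.
It depends only on $X$ and $\tau$.
Call $\sigma$ \emph{rigid} if
\begin{displaymath}
  |\mathcal N(\sigma)|\leq\exp(T/M^{2000}).
\end{displaymath}
The aim of this section is the following:
\begin{lemma}
  \label{lemma:rigid}
  All but $O(p(n)/m^2)$ partitions of $n$ have rigid diagrams.
\end{lemma}
The proof has two ingredients.
The first is that the maps $\Phi_I$ reveal most of the entropy of any random vector, and that they do better on sparse vectors (Lemma~\ref{lemma:entropy}).
The second converts small entropy into small Hamming distance (Lemma~\ref{lemma:distance}).
We use $I_1$ to locate $X$ up to a sparse error, and then apply $I_2$ to the error.

We write $H$ for entropy, $\mathrm I$ for mutual information and $\mathrm D$ for relative entropy, all with natural logarithms.
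We begin with a sparse version of the coin-weighing argument of Erd\H os and R\'enyi \cite{erdos-renyi}.
\begin{lemma}
  \label{lemma:coins}
  Let $k$ be large, and suppose that $K\geq2k$ and $\log K\leq k^{1/4}$.
  Put $t=\lceil50k\log(K/k)/\log k\rceil$.
  Consider a $t\times K$ matrix whose entries are independent, each being the difference of two independent fair bits.
  With probability at least $1/2$, it is injective on the vectors in $\{-2,\dotsc,2\}^K$ with at most $k$ non-zero entries.
\end{lemma}
\begin{proof}
  The difference of two such vectors has $i\leq2k$ non-zero entries, and there are at most $(8eK/i)^i$ differences for each $i\geq1$.
  By the Littlewood--Offord inequality of Erd\H os \cite{erdos}, a row annihilates a given difference with probability at most $\binom{2i}i4^{-i}\leq(3i)^{-1/2}$.
  So the probability of failure is at most
  \begin{displaymath}
    \sum_{i=1}^{2k}(8eK/i)^i(3i)^{-t/2}.
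  \end{displaymath}
  The terms with $i\leq\sqrt k$ are at most $(8eK)^{\sqrt k}3^{-t/2}\leq e^{-k/\log k}$.
  The others are at most $(4eK/k)^{2k}k^{-t/4}\leq(K/k)^{10k-12k}\leq4^{-k}$.
\end{proof}
Sums of a few random shifts of a long string were used to extract its entropy by Dziembowski and Maurer \cite{dziembowski-maurer}.
The next lemma is in the same spirit.
\begin{lemma}
  \label{lemma:entropy}
  Let $I$ be $I_1$ or $I_2$.
  Fix $\sigma$ outside $I$, and let $\sigma|_I$ have its law under $\PP$.
  Let $m^{-10}\leq\theta\leq6$.
  Let $U:\CC\to\{-2,\dotsc,2\}$ be a random function, independent of $\sigma|_I$, such that $|\supp U|\leq\theta T$ with probability at least $1-1/T$.
  Then
  \begin{displaymath}
    H\big(U\bigm|\sigma|_I,\Phi_I(U)\big)\ll Tm\exp\Big(-\frac{cm}{\theta\log m}\Big)+Te^{-\sqrt L/2}.
  \end{displaymath}
\end{lemma}
\begin{proof}
  Put $K=\lceil20L\rceil$, $k=\lceil\theta L/m\rceil$ and $\varepsilon=Te^{-\sqrt L/2}$.
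  Then $\sqrt L\leq k\leq L$, and Lemma~\ref{lemma:coins} applies with
  \begin{equation}
    \label{eq:t}
    t\ll\theta L(\log m)/m^2.
  \end{equation}
  Let $Z\subset I$ be an interval of length $500Y$.
  Let $W$ be any discrete random variable such that $(U,W)$ is independent of $\sigma|_Z$.
  We first show that
  \begin{equation}
    \label{eq:gain}
    \Delta:=H\big(\Phi_Z(U)\bigm|\sigma|_Z,W\big)\geq\frac{H(U\mid W)-\varepsilon}{8t}.
  \end{equation}

  Let $r=|\mathcal P(Z)|$, so $r\sim100Y/L$.
  Independently of $(U,W)$, we construct $2t$ correlated copies $\sigma_1,\sigma_1',\dotsc,\sigma_t,\sigma_t'$ of $\sigma|_Z$.
  Choose a set $S$ by including each site of $Z$ independently with probability $1/r$.
  At a site of $S$, give the copies independent fair bits.
  At a site $x\notin S$, give them one common bit, whose mean $\rho'(x)$ is defined by
  \begin{displaymath}
    \frac1{2r}+\Big(1-\frac1r\Big)\rho'(x)=\rho(x).
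  \end{displaymath}
  This is possible because $T^{-3/4}\ll\rho(x)\leq1/2$ on $Z$.
  Each copy has exactly the law of $\sigma|_Z$.
  Let $\omega$ denote all these choices, and let $\mathbf\Phi$ be the list of the $2t$ values of $\Phi_Z(U)$ computed from the copies.
  By subadditivity,
  \begin{equation}
    \label{eq:copies}
    H(\mathbf\Phi\mid\omega,W)\leq2t\Delta.
  \end{equation}

  For $p\in\mathcal P(Z)$ put $V_p=(U(a-p))_{a\in S}$.
  By subtraction, $\mathbf\Phi$ determines the numbers
  \begin{displaymath}
    \sum_{a\in S}\big(\sigma_i(a)-\sigma_i'(a)\big)U(a-p),\qquad1\leq i\leq t.
  \end{displaymath}
  They form the image of $V_p$ under a matrix which does not depend on $p$.
  Let $E$ be the event that $|S|\leq K$ and that this matrix is injective on vectors in $\{-2,\dotsc,2\}^S$ with at most $k$ non-zero entries.
  Since $\EE|S|\sim5L$, we have $|S|\leq K$ with probability $1-o(1)$.
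  Given any such $S$, the event $E$ has probability at least $1/2$, by Lemma~\ref{lemma:coins}.

  Given $U$ with $|\supp U|\leq\theta T$, the number of non-zero entries of $V_p$ is binomial with mean at most $\theta T/r\leq k/50$.
  So $V_p$ has more than $k$ non-zero entries with probability at most $e^{-k}+1/T\leq2e^{-k}$.
  Let $N_p=V_p$ if this happens and $|S|\leq K$, and let $N_p$ be a blank symbol otherwise.
  Then $H(N_p)\ll Ke^{-k}$, and hence $\sum_pH(N_p)\leq\varepsilon/4$.

  Put $\mathcal D=\CC\cap(S-\mathcal P(Z))$ on $E$, and $\mathcal D=\emptyset$ otherwise.
  This set depends only on $\omega$.
  The restriction $U|_{\mathcal D}$ is determined by $\omega$, $\mathbf\Phi$ and the $N_p$.
  For each $x\in\CC$, the $r$ sites $x+p$ lie in $Z$, so $x\in\mathcal D$ with probability at least
  \begin{displaymath}
    \tfrac12\big(1-(1-1/r)^r-o(1)\big)\geq\tfrac14.
  \end{displaymath}
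  Shearer's inequality \cite{shearer} says that an independent random set of coordinates, containing each coordinate with probability at least $\delta$, carries on average at least a fraction $\delta$ of the entropy.
  Together with (\ref{eq:copies}), it gives
  \begin{displaymath}
    \tfrac14H(U\mid W)\leq H\big(U|_{\mathcal D}\bigm|\omega,W\big)\leq2t\Delta+\varepsilon/4,
  \end{displaymath}
  which is (\ref{eq:gain}).

  Since $H(U\mid W,\sigma|_Z,\Phi_Z(U))=H(U\mid W)-\Delta$, we obtain
  \begin{displaymath}
    H\big(U\bigm|W,\sigma|_Z,\Phi_Z(U)\big)-\varepsilon\leq\Big(1-\frac1{8t}\Big)\big(H(U\mid W)-\varepsilon\big).
  \end{displaymath}
  The interval $I$ contains $\gg L/m$ disjoint intervals $Z$.
  Apply this inequality to each in turn, letting $W$ consist of $\sigma|_{Z'}$ and $\Phi_{Z'}(U)$ for the earlier intervals $Z'$.
  The required independence holds because $\Phi_{Z'}$ involves no site of $Z$.
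  The lemma now follows from (\ref{eq:t}) and $H(U)\leq|\CC|\log5\ll Tm$.
\end{proof}

The next lemma was suggested by the pinning technique of Montanari \cite{montanari}.
In place of revealing coordinates, we add independent noise and use linearity.
Let $\pi$ be the law of $\sigma|_\CC$ under $\PP$.
\begin{lemma}
  \label{lemma:distance}
  Let $\Psi$ be a linear map on $\Z^\CC$, and let $X$ have the law $\pi$ conditioned on a non-empty event $\mathcal B$.
  Let $\tilde X$ be a conditionally independent copy of $X$ given $\Psi(X)$.
  Let $X'$ have law $\pi$ and be independent of $(X,\tilde X)$, and put $V=X+X'$.
  Then
  \begin{displaymath}
    \EE|\supp(X-\tilde X)|\leq6\big(H(V\mid\Psi(V))-\log\pi(\mathcal B)\big).
  \end{displaymath}
\end{lemma}
\begin{proof}
  Put $u=X-\tilde X$ and $h=H(V\mid\Psi(V))$.
  The vector $\tilde V=V-u=\tilde X+X'$ has the same law as $V$, and $\Psi(\tilde V)=\Psi(V)$.
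  Therefore
  \begin{displaymath}
    \mathrm I(u;X)-\mathrm I(u;V)\leq H(u\mid V)=H(\tilde V\mid V)\leq H(\tilde V\mid\Psi(\tilde V))=h.
  \end{displaymath}
  On the other hand,
  \begin{align*}
    \mathrm I(u;X)&=\EE\,\mathrm D\big(\law(X\mid u)\,\|\,\pi\big)+\log\pi(\mathcal B),\\
    \mathrm I(u;V)&\leq\EE\,\mathrm D\big(\law(V\mid u)\,\|\,\pi*\pi\big).
  \end{align*}
  Hence
  \begin{equation}
    \label{eq:divergence}
    \EE\Big[\mathrm D\big(\law(X\mid u)\,\|\,\pi\big)-\mathrm D\big(\law(X\mid u)*\pi\,\|\,\pi*\pi\big)\Big]\leq h-\log\pi(\mathcal B).
  \end{equation}

  Each coordinate of $X$ takes only two values, so $u$ determines $X$ on $\supp u$.
  As $\pi$ is a product measure, the expression in brackets splits into one term for each site of $\supp u$, and one term for all the other sites together.
  Each term is non-negative, because convolution does not increase relative entropy.
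  If $x\in\supp u$ is a defect of $X$, and $\rho=\rho(x)$, then the term of $x$ is
  \begin{displaymath}
    \log\frac1\rho-(1-\rho)\log\frac1{2\rho}-\rho\log\frac1\rho=(1-\rho)\log2\geq\tfrac12\log2.
  \end{displaymath}
  Every site of $\supp u$ is a defect of exactly one of $X$ and $\tilde X$, and this pair is exchangeable.
  So the left side of (\ref{eq:divergence}) is at least $\frac14(\log2)\,\EE|\supp u|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:rigid}]
  Put $\kappa=M^{-200}$.
  Under $\PP$, the charge and the energy of $\sigma$ outside $\CC$ have variances $O(\kappa T)$ and $O(\kappa T^3m^2)$.
  With probability $1-O(m^{-2})$, they lie within $m\sqrt{\kappa T}$ and $m^2T\sqrt{\kappa T}$ of their respective means.
  By Lemma~\ref{lemma:transfer}, the same event has $\PP_n$-probability $1-O(m^{-2})$.
  On $\Omega$, it confines the charge and energy of $X$ to a fixed set of $O(m^3\kappa T^2)$ pairs, with energy at most $n$.
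  Let $\mathcal B$ be the event that they lie in this set.
  Then $\PP_n(\mathcal B)=1-O(m^{-2})$, and
  \begin{displaymath}
    T^{-2}\ll\PP(\mathcal B)\ll m^3\kappa,
  \end{displaymath}
  by (\ref{eq:omega}) and by Lemma~\ref{lemma:transfer} with $y=0$.
  Lemma~\ref{lemma:transfer} with $y=200Y$ gives
  \begin{displaymath}
    \PP_n(\mathcal B\text{ and not rigid})\ll\kappa^{-1}\,\PP(\mathcal B\text{ and not rigid})\ll m^3\,\PP(\text{not rigid}\mid\mathcal B).
  \end{displaymath}
  It suffices to show that the last probability is $O(m^{-10})$.
  From now on we work under $\PP(\,\cdot\mid\mathcal B)$, where $X$ and $\tau$ are still independent.

  Since the energy of $X$ is at most $n$, it has at most $2\sqrt n\leq3T$ defects.
  An independent sample $X'$ from $\pi$ has at most $2T$ defects on average, and so at most $3T$ except with probability $e^{-cT}$.
  Apply Lemma~\ref{lemma:entropy} to $V=X+X'$ with $I=I_1$ and $\theta=6$, and average over the sites outside $I_1$.
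  This gives
  \begin{displaymath}
    H\big(V\bigm|\tau,\Phi_{I_1}(V)\big)\leq Tm^{-21}.
  \end{displaymath}
  Let $\tilde X$ be a conditionally independent copy of $X$ given $\tau$ and $\Phi_{I_1}(X)$, and put $u=X-\tilde X$.
  Applying Lemma~\ref{lemma:distance} for each $\tau$ and averaging, we get $\EE|\supp u|\leq Tm^{-20}$.

  Let $U=u$ if $|\supp u|\leq Tm^{-10}$, and $U=0$ otherwise.
  Then $U=u$ with probability at least $1-m^{-10}$.
  The map $\Phi_{I_1}$ involves no site of $I_2$.
  So, given $\tau$ outside $I_2$, the function $U$ is independent of $\sigma|_{I_2}$.
  Lemma~\ref{lemma:entropy}, now with $I=I_2$ and $\theta=m^{-10}$, gives
  \begin{displaymath}
    H\big(U\bigm|\tau,\Phi_{I_2}(U)\big)\leq Te^{-m^2}.
  \end{displaymath}
  Put $\ell=\exp(m^{10}Te^{-m^2})$.
  Given $\tau$ and $\Phi_{I_2}(U)$, list the values of $U$ whose conditional probability is at least $1/\ell$.
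  There are at most $\ell$ of them.
  By Markov's inequality, $U$ is among them with probability at least $1-m^{-10}$.
  Since $\Phi_{I_2}(u)=\Phi_{I_2}(X)-\Phi_{I_2}(\tilde X)$, we obtain a list of at most $\ell$ vectors, determined by $\tau$, $\tilde X$ and $\Phi_{I_2}(X)$, which contains $X$ with probability at least $1-2m^{-10}$.

  Now condition on $\tau$, $\tilde X$, $\Phi_{I_1}(X)$, $\Phi_{I_2}(X)$, and the charge and energy of $X$.
  The list and the fibre $\mathcal N(\sigma)$ are then fixed.
  Moreover $X$ is uniform on the fibre, because its probability depends only on its charge and energy, and $\tilde X$ gives no further information.
  If $|\mathcal N(\sigma)|>m^{10}\ell$, then $X$ lies in the list with conditional probability less than $m^{-10}$.
  So $|\mathcal N(\sigma)|>m^{10}\ell$ has probability at most $3m^{-10}$.
  Finally, $m^{10}\ell\leq\exp(Te^{-2000m})=\exp(T/M^{2000})$.
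\end{proof}

\section{Proof of Theorem~\ref{theorem:cores}}
\label{sec:proof}
Call $\la$ \emph{good} if it is regular and the diagrams of both $\la$ and $\la'$ are rigid.
By Lemmas~\ref{lemma:regular} and~\ref{lemma:rigid}, all but $O(p(n)/\log\log n)$ partitions are good.
Let $\mathcal E$ be the set of good $\la$ which are close to some good $\mu\notin\{\la,\la'\}$.
We will show that $\mathcal E$, viewed as a set of diagrams, is negligible.
The theorem then holds with $\mathcal G$ the set of good partitions outside $\mathcal E$.

For each $\la\in\mathcal E$ choose such a $\mu$, conjugated if necessary, and an integer $s$ as in Lemma~\ref{lemma:tails}.
Put
\begin{displaymath}
  u(x)=\xi_\la(x)-\xi_\mu(x+s).
\end{displaymath}
This function is supported on $|x|<120Y$.
It is non-zero, for otherwise comparing charges would give $s=0$ and $\mu=\la$.
Let $Q$ be the set of primes $p>\sqrt n$ which are not concordant.
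They are at most $n$, and $|Q|\leq M$.

Let $F=[1000Y,1000Y+T]$, and fix the values of a diagram outside $F$.
Let $\mathcal U$ be the set of triples $(s,Q,u)$ coming from those $\la\in\mathcal E$ whose diagrams take these values.
We will bound the size of $\mathcal U$, and then the probability that the sites of $F$ are compatible with a given triple.

There are $n^{O(M)}$ pairs $(s,Q)$; fix one.
The fixed values determine $\sigma_\mu$ on $|x|\geq R/2$, and hence the maps $\Phi_{I_1}$ and $\Phi_{I_2}$ belonging to $\mu$.
They also determine the translated diagram $\xi_\la(\,\cdot-s)$ on $\CC$; let $X_0$ be the restriction of its function $\sigma$ to $\CC$.
Put $X_\mu=\sigma_\mu|_\CC$.
Then $X_0-X_\mu=u(\,\cdot-s)$, so $X_\mu$ determines $u$.
By Lemma~\ref{lemma:linear},
\begin{displaymath}
  \Phi_p^{\sigma_\mu}(X_0-X_\mu)=w_p(\mu)-w_p(\la)\qquad\text{for }p\in\mathcal P(I_1)\cup\mathcal P(I_2).
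\end{displaymath}
The right side vanishes for $p\notin Q$, and lies in $[-n,n]$ for $p\in Q$.
So there are only $n^{O(M)}$ possibilities for the charge and energy of $X_\mu$ together with its images under $\Phi_{I_1}$ and $\Phi_{I_2}$.
All the $X_\mu$ with the same such data lie in one fibre, which is the fibre of a rigid diagram.
It follows that
\begin{equation}
  \label{eq:list}
  |\mathcal U|\leq n^{O(M)}\exp(T/M^{2000})\leq\exp(2T/M^{2000}).
\end{equation}

Now fix $(s,Q,u)\in\mathcal U$.
By Lemma~\ref{lemma:linear}, the diagram $\sigma$ of any $\la$ giving rise to this triple satisfies
\begin{equation}
  \label{eq:test}
  \Phi_p^\sigma(u)=0\qquad\text{for all primes }p>240Y\text{ outside }Q.
\end{equation}
Let $x_0$ be the largest site of $\supp u$.
There are $\gg T/L$ primes $p\notin Q$ with $x_0+p\in F$, and they exceed $880Y$.
For such a prime and $x\in\supp u$, the site $x+jp$ can lie in $F$ only if $j=1$.
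Thus $x_0+p$ is the largest site of $F$ occurring in (\ref{eq:test}), and its coefficient is $u(x_0)\neq0$.

Reveal the sites of $F$ from left to right under $\PP$.
At each site $x_0+p$, at most one value is compatible with (\ref{eq:test}) and the values already seen.
That value has probability at most $1-\rho(x_0+p)\leq1-cM^{-1000}$.
So (\ref{eq:test}) holds with conditional probability at most $\exp(-cT/M^{1001})$.
Summing over $\mathcal U$ by (\ref{eq:list}), and averaging over the sites outside $F$, we get
\begin{displaymath}
  \PP(\mathcal E)\leq\exp\big(2T/M^{2000}-cT/M^{1001}\big)\leq e^{-\sqrt T}.
\end{displaymath}
This completes the proof of Theorem~\ref{theorem:cores}.\qed

\section{Other Character Values}
\label{sec:values}
To pass from dimensions to other character values, we first need to know that these values rarely vanish.
\begin{lemma}
  \label{lemma:nonzero}
  If $\gamma\in S_n$ moves exactly $k$ points, then $\chi_\la(\gamma)=0$ for at most $O(kn^{-1/4}p(n))$ partitions $\la$ of $n$.
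\end{lemma}
\begin{proof}
  We may assume that $k>0$.
  Let $\nu$ be the partition of $k$ formed by the non-trivial cycles of $\gamma$.
  By a theorem of Kerov and Olshanski \cite{kerov-olshanski} (see also \cite{okounkov-olshanski}), the normalized character
  \begin{displaymath}
    n(n-1)\dotsm(n-k+1)\,\chi_\la(\gamma)/f_\la
  \end{displaymath}
  is given by a polynomial of degree $k$ in $\la_1,\dotsc,\la_n$, whose homogeneous part of degree $k$ is $\prod_i(\la_1^{\nu_i}+\dotsb+\la_n^{\nu_i})$.

  Fix $\la_4,\la_5,\dotsc$.
  This fixes $N=\la_1+\la_2+\la_3-3\la_4$.
  The remaining choices are the non-negative integers $b=\la_2-\la_3$ and $b'=\la_3-\la_4$ with $2b+3b'\leq N$, and there are $\gg(N+1)^2$ of them.
  The resulting polynomial in $b$ and $b'$ is not zero, because its leading coefficient in the direction $(1,1,-2)$ of $(\la_1,\la_2,\la_3)$ is $\prod_i(2+(-2)^{\nu_i})\neq0$.
  So it has at most $k(N+1)$ zeros in $\{0,\dotsc,N\}^2$.
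  When $N\geq n^{1/4}$, the proportion of zeros is therefore $O(kn^{-1/4})$.

  If $N<n^{1/4}$, then $\la_1-\la_2<j:=\lceil n^{1/4}\rceil$.
  The number of such partitions is $p(n)-p(n-j)$, which is $O(n^{-1/4}p(n))$ by the Hardy--Ramanujan formula.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{theorem:values}]
  By Lemma~\ref{lemma:nonzero}, we may assume that $\chi_\la$ vanishes neither at $\gamma$ nor at a transposition.
  We may also assume that $\la\neq(n)$, and that $\la$ has the property in Theorem~\ref{theorem:refined} with $A+2$ in place of $A$.

  Let $\gamma$ move $k$ points, and let $K\leq n^k$ be the size of its conjugacy class.
  For every $\mu$, the central character $K\chi_\mu(\gamma)/f_\mu$ is an integer of absolute value at most $K$.
  If $|\chi_\mu(\gamma)|=|\chi_\la(\gamma)|$, then $f_\la/f_\mu$ is a ratio of two positive integers at most $n^k$.
  Such a ratio involves at most $2k\log_2n\leq(\log n)^{A+2}$ primes, so $\mu\in\{\la,\la'\}$.
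  This proves (1).
  For odd $\gamma$ we have $\chi_{\la'}(\gamma)=-\chi_\la(\gamma)\neq\chi_\la(\gamma)$, which gives (2).

  For (3), recall from \cite[Section~3]{aps} that
  \begin{displaymath}
    g_\mu=\frac{f_\mu}{n(n-1)}\Big(\binom n2-\sum_{(i,j)\in\mu}(j-i)\Big).
  \end{displaymath}
  As $\la\neq(n)$, we have $g_\la\neq0$.
  So if $g_\mu=g_\la$, then $f_\la/f_\mu$ is a ratio of two positive integers at most $n^2$, and again $\mu\in\{\la,\la'\}$.
  Finally, $g_{\la'}-g_\la=f_\la-2g_\la$ is the value of $\chi_\la$ at a transposition, which is not zero.
\end{proof}

\end{document}
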